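\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=2.7cm]{geometry}

\newcommand{\A}{\mathbb A}\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}\newcommand{\C}{\mathbb C}
\newcommand{\cU}{\mathcal U}\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}
\newcommand{\cR}{\mathcal R}\newcommand{\cA}{\mathcal A}\newcommand{\sC}{\mathsf C}
\newcommand{\eps}{\varepsilon}\newcommand{\pa}{\partial}
\newcommand{\Int}{\operatorname{int}}\newcommand{\Leb}{\operatorname{Leb}}

\newtheorem{thm}{Theorem}\renewcommand{\thethm}{\Alph{thm}}
\newtheorem*{thmnonb}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{Def}[lemma]{Definition}
\numberwithin{equation}{section}
\newcounter{paraga}[section]
\newcommand{\paraga}{\medskip\stepcounter{paraga}\noindent{\bf\arabic{section}.\arabic{paraga}}\ \ }

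\begin{document}

\title{Ergodicity on the complement of the KAM tori\\ in Gevrey near-integrable systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A small perturbation of the Hamiltonian $\frac12|r|^2$ on $\A^N=T^*\T^N$ is never ergodic, since most of its orbits lie on KAM tori. We prove that invariant tori can be the only obstruction. For $N\ge9$ and any Gevrey exponent $\alpha>1$, we construct perturbations of arbitrarily small size $\eps$ for which phase space is the union of Diophantine Lagrangian invariant tori, a null set, and an open set $\cU$. On every surface of positive energy, $\cU$ is dense and is a single ergodic component, of positive entropy. Thus almost every orbit is either quasiperiodic or dense in its energy surface.

The same construction gives near-integrable exact symplectic maps of $\A^n$, $n\ge8$, for which almost every orbit outside the KAM tori is dense in $\A^n$. In both cases the diffusing orbits fill a measure at least $c\,\eps^{3/2}$ in a fixed compact region, whereas wandering sets are known to be exponentially small.
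\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\addtocounter{section}{-1}
\section{Introduction}

\paraga Consider on $\A^N=\T^N\times\R^N$ a Hamiltonian $H(\theta,r)=\frac12|r|^2+f(\theta,r)$, with $f$ smooth and of size $\eps$. By KAM theory, invariant Lagrangian tori fill any bounded region up to a set of measure $O(\sqrt\eps)$ \cite{Po}. When $N\ge3$ these tori do not separate the energy surfaces. Since the work of Arnold \cite{Ar} and Chirikov \cite{Ch}, the customary picture has been that a single chaotic web runs between them and comes close to every point of the energy surface.

This picture is an ergodic hypothesis for the complement of the invariant tori. Our purpose is to show that it holds, literally, for suitable Gevrey perturbations, and to bound from below the measure of the web.

\paraga Our starting point is the work of Lazzarini, Marco and Sauzin \cite{LMS}, which continues \cite{MS1,MS2}. They obtain sets of diffusing orbits of positive measure, in the form of wandering domains of Gevrey near-integrable maps. They also prove that a wandering set contained in a given compact region has exponentially small measure. A larger set of diffusing orbits must therefore consist essentially of recurrent points, and calls for ergodic methods.

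\paraga Two other lines of work are close to our subject. The first concerns individual orbits. Herman \cite{He} asked for a small perturbation of $\frac12|r|^2$ with an orbit dense in an energy surface. Kaloshin and Saprykina \cite{KS} found an orbit whose closure has maximal Hausdorff dimension. Kaloshin, Zhang and Zheng \cite{KZZ}, and then Guardia and Kaloshin \cite{GK}, found orbits accumulating on a set of KAM tori of positive measure. These results do not estimate the measure of the set of such orbits.

The second concerns chaotic sets of positive measure. Burago, Chen and Ivanov \cite{BCI}, following \cite{BI,BT}, created positive metric entropy near any Liouville torus by a small, localized perturbation. Hu, Pesin and Talitskaya \cite{HPT} built a volume preserving diffeomorphism with an open dense chaotic component, whose complement has positive measure and zero Lyapunov exponents. The corresponding problem for near-integrable systems is listed as open in \cite{GK}. For degenerate integrable systems, to which KAM theory does not apply, ergodic perturbations go back to Katok \cite{Ka}.

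\paraga Our main results are \textbf{Theorem~\ref{A}} for flows and \textbf{Theorem~\ref{B}} for maps. The construction has three stages.

\begin{enumerate}[--]
\item \textbf{Theorem~\ref{C}} gives a near-integrable Hamiltonian $G$ on $\A^4$ with a dense family of periodic domains and with no non-zero Lyapunov exponent. We take the product of two copies of $G$ with an integrable system. Whenever one of the two copies is in a periodic domain, three degrees of freedom are at rest.

\item \textbf{Theorem~\ref{D}} puts in these three degrees of freedom a very slow copy of the geodesic flow of a hyperbolic surface. However slow, it dominates the rest of the dynamics. We pack such copies so as to fill the available region up to a null set, and we join them in such a way that the hyperbolic directions pass continuously from one copy to the next.

\item \textbf{Theorem~\ref{E}} couples the geodesic flow with the other variables and makes the whole region ergodic on each energy level.
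\end{enumerate}

Several ingredients come from earlier work. Using a periodic domain in one factor to act on another factor is the idea of the coupling lemma of \cite{MS1,MS2}, which is due to Herman. Pendula with degenerate maxima are used in \cite{LMS}, and periodic spots in \cite{GT,BCI}. The symplectic embedding of a hyperbolic geodesic flow in Euclidean space is taken from \cite{BI}. Coupling with an Anosov system to obtain ergodicity appears in \cite{SW}, a degree argument for accessibility in \cite{DW}, and the exhaustion of an open set by uniformly partially hyperbolic sets in \cite{HPT}. We rely on the theorem of Burns and Wilkinson \cite{BW}.

\paraga Section~\ref{s1} contains the statements. Theorems~\ref{C}, \ref{D} and~\ref{E} are proved in Sections~\ref{s2}, \ref{s3} and~\ref{s4}, and Theorems~\ref{A} and~\ref{B} in Section~\ref{s5}. Two appendices collect facts on Gevrey functions and on flows with zero exponents.

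\section{Presentation of the results}\label{s1}

\subsection{Ergodicity outside the KAM tori---Theorems~\ref{A} and~\ref{B}}

Let $\T=\R/\Z$ and $h(r)=\frac12|r|^2$. The symplectic form is $\Omega=\sum d\theta_i\wedge dr_i$, the field $X_H$ is defined by $\iota_{X_H}\Omega=dH$, and $\Phi^H$ is its time-one map. For $\alpha>1$ and $L>0$ we use the Gevrey norm of \cite{MS1,LMS},
\[
\|f\|_{\alpha,L}=\sum_{\ell}\frac{L^{|\ell|\alpha}}{\ell!^{\alpha}}\,\sup_{\A^N}|\pa^\ell f| .
\]
For the difference of two maps we add the norms of the components of a lift.

A \emph{KAM torus} is an embedded invariant Lagrangian torus on which the dynamics is smoothly conjugate to a Diophantine linear flow, or to a Diophantine translation. It need not be a graph over $\T^N$.

\begin{thm}[Flows]\label{A}
Let $N\ge9$, $\alpha>1$ and $L>0$. There exists $c>0$ such that, for each $\eps\in(0,1]$, one can find a Hamiltonian $H$ on $\A^N$ with $\|H-h\|_{\alpha,L}\le\eps$ and an invariant open set $\cU$ with the following properties.
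\begin{enumerate}[(i)]
\item Lebesgue almost every point of $\A^N\setminus\cU$ lies on a KAM torus.
\item For every $e>0$, the level $H^{-1}(e)$ is compact and regular, and $\cU\cap H^{-1}(e)$ is dense in it. The flow on $\cU\cap H^{-1}(e)$ is ergodic for the Liouville measure and has positive metric entropy.
\item $\Leb(\cU\cap\{|r|\le1\})\ge c\,\eps^{3/2}$.
\end{enumerate}
\end{thm}

By (ii), almost every orbit in $\cU\cap H^{-1}(e)$ is dense in $H^{-1}(e)$. Hence $\cU$ coincides with the complement of all KAM tori up to a null set. In particular the orbits asked for by Herman exist, and form a set of positive measure, on every positive energy level.

\begin{thm}[Maps]\label{B}
Let $n\ge8$, $\alpha>1$ and $L>0$. There exists $c>0$ such that, for each $\eps\in(0,1]$, one can find an exact symplectic diffeomorphism $\Psi$ of $\A^n$ with $\|\Psi-\Phi^h\|_{\alpha,L}\le\eps$ and an invariant open dense set $\cU$ with the following properties.
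\begin{enumerate}[(i)]
\item Almost every point of $\A^n\setminus\cU$ lies on a KAM torus.
\item $\Psi$ is ergodic on $\cU$ for the Lebesgue measure.
\item $\Leb(\cU\cap\{|r|\le1\})\ge c\,\eps^{3/2}$.
\end{enumerate}
\end{thm}

Almost every orbit in $\cU$ is then dense in $\A^n$, and so has unbounded actions.

\subsection{The three stages of the construction---Theorems~\ref{C}, \ref{D} and~\ref{E}}\label{stages}

From now on \emph{smooth} means locally of Gevrey class $\alpha$ for every $\alpha>1$. A \emph{move} replaces a smooth function $F$ by a member of a smooth family $(F_\eta)$ such that $F_0=F$ and $F_\eta=F$ outside a fixed compact set. A \emph{limit of moves} is the limit of a sequence of moves in which each parameter $\eta$ may be taken as small as we wish, once the previous ones are fixed. We always take the parameters so small that the limit is smooth (Appendix~\ref{appA}).

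A flow $\phi^t$ is \emph{tame} if $|t|^{-1}\log\|D\phi^t\|\to0$ as $t\to\pm\infty$, uniformly on each compact invariant set. A Hamiltonian is tame if its flow is (Appendix~\ref{appB}).

\begin{Def}
Let $G$ be a Hamiltonian on $\A^4$.

A \emph{box} is an open set with symplectic coordinates $\cB=W\times P$, where $W=\T\times\mathcal J$ has coordinates $(\vartheta,J)$, $\mathcal J$ is a bounded interval and $P\subset\C^3$ is a polydisc centred at $0$. We require that the coordinates extend to a neighbourhood of $\overline W\times\overline P$, on which $G$ is a function of $J$ alone.

A \emph{KAM family} is a compact set which reads $\T^4\times Z$ in some symplectic coordinates $(\varphi,I)$ and carries the flow $\dot\varphi=\omega(I)$, $\dot I=0$, where $\omega$ is smooth and $\det D\omega\ne0$ on $Z$.
\end{Def}

\begin{thm}[Dense periodic domains]\label{C}
Given $\alpha>1$ and $L>0$, there exists $c>0$ such that for each $\eps\in(0,1]$ there is a smooth tame Hamiltonian $G$ on $\A^4$ with $\|G-h\|_{\alpha,L}+\|\Phi^G-\Phi^h\|_{\alpha,L}\le\eps$ and the following properties.
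\begin{enumerate}[(i)]
\item $G=0$ on $\{r=0\}$, and $r\cdot\pa_rG\ge\frac12|r|^2$.
\item There is a sequence of boxes $\cB_a=W_a\times P_a$, with pairwise disjoint closures contained in $\A^4_*=\{r\neq0\}$ and with $\sup_{\cB_a}G\le2\inf_{\cB_a}G$. Their union is dense and has measure at least $c\,\eps^{3/2}$ in $\{|r|\le\frac34\}$.
\item Up to a null set, the complement of the boxes is a countable union of KAM families disjoint from the boxes.
\end{enumerate}
\end{thm}

On $\A^N=\A^4\times\A^4\times\A^{N-8}$, $N\ge9$, we set
\begin{equation}\label{H0}
H_0=G(x_1)+G(x_2)+h'(r'),\qquad h'=\tfrac12|r'|^2\quad\text{or}\quad h'=\tfrac12(r_9^2+\dots+r_{N-1}^2)+r_N .
\end{equation}
Let $\cR\subset\A^8$ be the open dense set where at least one of $x_1,x_2$ lies in a box.

Let $S$ be the closed hyperbolic surface obtained by doubling a pair of pants along its geodesic boundary. We write $Y$ for its unit cotangent bundle, $\lambda$ for the contact form, $R$ for the geodesic vector field and $E=|p|$ for the norm on $T^*S$. Off the zero section, $T^*S$ is $Y\times(0,\infty)$ with the form $-d(E\lambda)$.

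\begin{Def}
Let $(X,\Omega_X)$ be a symplectic manifold. A \emph{tame base} is an open set $\cC\subset X\times\R$ with a smooth function $E_0\colon\cC\to(0,\infty)$ such that:
\begin{enumerate}[(a)]
\item every non-empty slice $C_e=\{x\mid(x,e)\in\cC\}$ is connected;
\item the flow $\psi^t$ on $\cC$ defined by $\dot x=-X_{E_0(\cdot,e)}$, $\dot e=0$ is tame and has a smooth proper first integral $\sigma\colon\cC\to[0,\infty)$.
\end{enumerate}
\end{Def}

\begin{thm}[Filling by a geodesic flow]\label{D}
There are an open set $\cU'\subset\cR$ of full measure in $\cR$ and a symplectic identification
\[
\cU:=\cU'\times\A^{N-8}=\{\,|p|<\delta(x)\,\}\subset T^*S\times X,
\]
where $X$ is a symplectic manifold and $\delta$ a positive function on $X$, with the following property. There is a limit of moves $H_*$, starting from $H_0$ and supported in $\cU$, which leaves $\cU$ invariant, depends only on $(E,x)$ in $\cU$, and satisfies $\pa_EH_*<0$ for $0<E<\delta(x)$. The image $\cC$ of this region under $(E,x)\mapsto(x,H_*)$, with the inverse function $E=E_0(x,e)$, is a tame base.
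\end{thm}

Let $(\cC,E_0)$ be a tame base, $\dim X=2d$, and let $f$ be a function on $Y\times\cC$ with $E:=E_0+f>0$. On $Y\times C_e$ the kernel of the closed form $\Omega_f=\Omega_X-d(E\lambda)$ is spanned by
\begin{equation}\label{Vf}
V_f=R+\xi-X_E,\qquad\text{where } \xi\in\ker\lambda\subset TY\ \text{ and }\ E\,\iota_\xi d\lambda=dE\ \text{ on }\ker\lambda .
\end{equation}
Here $X_E$ is the Hamiltonian field in the variable $x$. Since $\iota_{V_f}(\lambda\wedge\Omega_f^{d+1})=\Omega_f^{d+1}$ is closed, $V_f$ preserves the volume $E\nu$, where $\nu=\lambda\wedge d\lambda\wedge\Omega_X^d$. The flow of $V_0$ is the product of the geodesic flow $g^t$ and of $\psi^t$.

\begin{thm}[Ergodic coupling]\label{E}
For every tame base there is a limit of moves $f$ on $Y\times\cC$, starting from $0$ and with $|f|\le E_0/2$, such that:
\begin{enumerate}[(i)]
\item for every $e$, each measurable union of orbits of $V_f$ in $Y\times C_e$ is null or has null complement;
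\item there are a continuous nowhere zero vector field $\xi^u$, tangent to the sets $Y\times C_e$, and a continuous function $a\ge\frac12$ such that the local flow $\phi^t$ of $V_f$ satisfies
\begin{equation}\label{expand}
D\phi^t\,\xi^u=\exp\Big(\int_0^ta\circ\phi^s\,ds\Big)\,\xi^u\circ\phi^t .
\end{equation}
\end{enumerate}
\end{thm}

\subsection{Further comments}

The bound $N\ge9$ comes from two factors with four degrees of freedom and one more factor which exchanges energy with them. We do not treat $3\le N\le8$. The examples are very special, and we claim nothing about generic or analytic perturbations.

For $\cU\cap\{|r|\le1\}$, KAM theory gives the upper bound $O(\eps^{1/2})$, and we do not know the best exponent between $1/2$ and $3/2$. In any case, Theorem~\ref{B} shows that the exponentially small bound of \cite{LMS} for wandering sets has no analogue for the set of unbounded orbits.

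\section{Periodic domains in $\A^4$---proof of Theorem~\ref{C}}\label{s2}

\subsection{Charts}

A \emph{chart} for $G$ is an open set with symplectic coordinates $(\varphi,I)\in\T^4\times Q$ in which $G=g(I)$. It is \emph{of rank $m$} if $g$ depends only on $I_1,\dots,I_m$.

Suppose that on an open set $D$ the Hamiltonian $G$ is a function of a smooth map $F\colon D\to\R^4$. Suppose that $F$ is a submersion almost everywhere, and that its regular fibres are Lagrangian with compact components. By Sard's theorem almost every point is on a regular fibre. By the Liouville--Arnold theorem, $D$ is then a countable disjoint union of charts, up to a null set. The actions are the integrals of a primitive of $-\Omega$ along a basis of cycles, and they may be changed by any element of $GL(4,\Z)$.

We fix a smooth function $U\colon\T\to\R$, equal to $\frac12\theta^2$ for $|\theta|\le\frac14$ and positive elsewhere, such that $U''=0$ at each critical point other than $0$. In the next two subsections the wells have frequency parameter $\eta=2\pi/q$, with $q$ a large integer.

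\subsection{A large chart of rank one}\label{first}

Let $a\ge0$ be a smooth function with compact support in $(0,\infty)\times\R$ such that $a(e,s)=\frac14(\sqrt{2e}+s)^2$ near the arc $\{(s^2/2,s)\mid\frac14\le s\le\frac12\}$. For small $\eta$ the equation
\[
G_0=\tfrac12|r|^2+\eta^2a(G_0,r_4)\big(U(\theta_1)+U(\theta_2)+U(\theta_3)\big)
\]
has a unique solution $G_0$. It is obtained from $h$ by a move with parameter $\eta^2$, supported in $\A^4_*$.

Put $F_i=\frac12r_i^2+\eta^2a(G_0,r_4)U(\theta_i)$ for $i\le3$, so that $G_0=\frac12r_4^2+F_1+F_2+F_3$. The map $(F_1,F_2,F_3,r_4)$ is a submersion where $r_1r_2r_3\neq0$. Its regular fibres are products of four compact curves, hence Lagrangian. So $\A^4_*$ is a disjoint union of charts up to a null set.

The level $\{G_0=e\}$, $e>0$, is also a regular level of the Hamiltonian obtained by replacing $a(G_0,r_4)$ with $a(e,r_4)$. That Hamiltonian is the sum of $\frac12r_4^2$ and of three commuting pendula without hyperbolic equilibria. By Lemmas~\ref{tame1} and~\ref{tame2}, $G_0$ is tame.

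In the region $\frac14<r_4<\frac12$, $0<F_i<c_0\eta^2$, with $c_0$ a small constant, the first three curves are ellipses of areas $A_i=2\pi F_i/(\eta\sqrt a)$. Therefore
\[
\frac{\sqrt a}{q}\,(A_1+A_2+A_3)=G_0-\tfrac12r_4^2=\sqrt a\,\big(\sqrt{2G_0}-r_4\big).
\]
Thus $G_0$ is a function of the single action $A_1+A_2+A_3+qr_4$. This region is a chart of rank one, contained in $\{|r|\le\frac34\}$. Its measure is at least a constant times $\eta^3$. We choose $q$ so that $\eta^2$ is comparable to $\eps$ and the first move uses at most half of the margins allowed in Theorem~\ref{C}.

\subsection{Lowering the rank}

\begin{lemma}\label{rank}
Let $G$ be tame, let $D$ be a chart of rank $m\ge2$ on which $dG\ne0$, and let $O$ be an open set meeting $D$. By two arbitrarily small moves supported in $D$ one obtains a tame Hamiltonian for which $D$ is, up to a null set, a countable disjoint union of charts, one of which has rank $m-1$ and meets $O$.
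\end{lemma}

\begin{proof}
Pick $(\varphi^0,I^0)\in O\cap D$ and a non-zero $v\in\R^m$ with $dg(I^0)v=0$. The first move adds a small multiple of $\sum_{i\le m}(I_i-I^0_i)^2$, cut off away from $I^0$, so that $g''(I^0)(v,v)\ne0$. Approximate the direction of $v$ by that of a primitive integer vector, and move $I^0$ slightly along this vector to a point where the corresponding derivative of $g$ vanishes. After a change of coordinates in $GL(m,\Z)$ and a translation of the angles, we may assume that $(0,I^0)\in O$ and that
\[
\pa_1g=0,\qquad \pa_2g\ne0,\qquad\pa_1^2g/\pa_2g>0\qquad\text{at }I^0 .
\]
Near $I^0$ we solve $g(I)=e$ as $I_2=-k_0(I_1,\mu)$, where $\mu=(e,I_3,I_4)$. Then $\pa_{I_1}^2k_0>0$, and Taylor's formula gives $k_0=\bar k(\mu)+\frac12y^2$ with $y=y(I_1,\mu)$ smooth and $y':=\pa_{I_1}y>0$. The function $\bar k$ depends only on $e,I_3,\dots,I_m$, and $\pa_e\bar k\neq0$.

Let $b(I_1,\mu)\ge0$ have small compact support and be equal to $1/y'^2$ near the point corresponding to $I^0$. The second move defines the new Hamiltonian $G$ by the implicit equation
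\[
I_2+k(\varphi_1,I_1,G,I_3,I_4)=0,\qquad k=k_0+\eta^2b(I_1,\mu)\,U(\varphi_1).
\]
It commutes with $I_2,I_3,I_4$. At a critical point of $k$ in $(\varphi_1,I_1)$ we have $b=0$ or $U'=0$. In either case $\pa_{\varphi_1}\pa_{I_1}k=0$ and $\pa^2_{\varphi_1}k\ge0$, while $\pa^2_{I_1}k>0$ for small $\eta$. So this critical point is not hyperbolic. In these two variables $G$ has the same critical points as $k$, with proportional Hessians. By Lemma~\ref{tame2}, $G$ is tame.

Near the support of the move, $(G,I_2,I_3,I_4)$ is a submersion outside the hypersurface $\pa_{I_1}k=0$. This gives the decomposition into charts.

Finally let $x=\varphi_1/y'$. For fixed $\mu$ we have $dx\wedge dy=d\varphi_1\wedge dI_1$, and $k=\bar k+\frac12(y^2+\eta^2x^2)$ near the centre of the well. The small level curves of $k$ thus enclose the area $A=q(k-\bar k)$. On the corresponding tori,
\[
A+qI_2+q\,\bar k(G,I_3,I_4)=0 .
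\]
Hence $G$ is a function of the $m-1$ actions $A+qI_2,I_3,\dots,I_m$. These tori accumulate on $(0,I^0)$, so some of them meet $O$.
\end{proof}

\subsection{End of the proof}

Let $(O_k)_{k\ge1}$ be a basis of non-empty open sets of $\A^4$. We construct tame Hamiltonians $G_k$. At each stage, $\A^4_*$ is up to a null set the disjoint union of finitely many \emph{frozen} charts of rank one, finitely many nowhere dense \emph{frozen} KAM families, and countably many \emph{free} charts. All moves are supported in free charts. At stage $0$ only the chart of Section~\ref{first} is frozen. Stage $k$ has two parts.

If $O_k$ meets no frozen chart, it meets a free one. Three applications of Lemma~\ref{rank} give a chart of rank one meeting $O_k$, which we freeze.

Next, in finitely many free charts, we add to $g$ a function $\eta\chi(I)|I|^2/2$, where $\chi=1$ on a large compact subset $Q'$ of $Q$. By Fubini's theorem, for almost every $\eta$ we have $\det(g''+\eta\,\mathrm{Id})\ne0$ almost everywhere. We freeze $\T^4\times Z$, where $Z\subset\Int Q'$ is compact and nowhere dense and the determinant does not vanish on $Z$. The set $\T^4\times(Q\setminus Z)$ remains a free chart. We do this so that the free charts keep a measure less than $1/k$ in $\{|r|\le k\}$.

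Since $G_k$ is tame and proper, there is $T_k>0$ such that $\|D\Phi^{\pm T_kG_k}\|<\exp(T_k/k)$ on $\{|r|\le k\}$. We take the later moves so small that the limit $G$ satisfies the same inequality with $\le$. Then $G$ is tame. Property (i) and the norm bounds hold if the moves are small, and the dynamics on the frozen sets is never changed.

By Vitali's theorem in the variables $(I_1,\varphi_2,I_2,\varphi_3,I_3,\varphi_4,I_4)$, each frozen chart is, up to a null set, a union of small boxes with pairwise disjoint closures contained in the chart. This gives (ii) and (iii).\qed

\section{Filling by a geodesic flow---proof of Theorem~\ref{D}}\label{s3}

We fill $\cR$ with three kinds of \emph{pieces}: tubes, blocks and bridges. Each is the product of a disc bundle $\{|p|<\delta\}\subset T^*S$ with a symplectic manifold, its \emph{base}. We shall use the following elementary fact several times.
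\begin{itemize}
\item[$(*)$] If $A$ is closed in a connected manifold $O$ and has an open neighbourhood $O'$ with $O'\setminus A$ connected, then $O\setminus A$ is connected.
\end{itemize}

\subsection{Cells and tubes}

Embed $S$ analytically in $\R^3$, with unit normal $\mathsf n$ and with a tubular neighbourhood of radius $2$. For $\rho>0$, let $\iota_\rho$ be the cotangent lift of $(s,t)\mapsto\rho s+t\,\mathsf n(s)$. Writing $z_0\in\C=T^*\R$ with $\operatorname{Re}z_0=t$, this is a symplectic embedding of $T^*S\times\{|\operatorname{Re}z_0|<2\rho\}$ in $T^*\R^3=\C^3$. Put
\[
\sC(\rho)=\iota_\rho\big(\{|p|\le\rho^2,\ |z_0|\le\rho\}\big)=\rho\,\sC(1),\qquad \Delta(\rho)=\{q\in\R^3\mid |q|\le\rho\max_S|s|\}.
\]
A \emph{cell} of scale $\rho$ is a translate of $\sC(\rho)$. Its \emph{ball} is the same translate of the closed ball of radius $D\rho$, where $D\ge1$ is fixed so that the ball contains $\sC(\rho)\cup\Delta(\rho)$ in its interior. A cell occupies a fixed proportion of its ball, and its boundary is null. By $(*)$, removing it does not disconnect an open set containing it.

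We fill each $P_b$ with disjoint cells, up to a null set, by repeating the following operation. Choose finitely many disjoint closed balls in the part not yet covered, filling at least half of its volume, and put a cell in each. Enumerate the cells of all boxes as $\sC_1,\sC_2,\dots$, respecting the order of construction in each box. Say that $\sC_j\subset P_{b(j)}$ has scale $\rho_j$ and ball $B_j$. Then $B_j$ meets no earlier cell of the same box.

Fix an infinite set $\cA_0$ of indices $a$ along which $\sup_{\cB_a}G\to0$; it exists by Theorem~\ref{C}(ii). Let $\cA_j=\cA_0\cup\{b(1),\dots,b(j)\}$. For $a\in\cA_j$ choose closed polydiscs $P_a^j\subset P_a$, centred at $0$ and with positive radii, such that
\[
P_a^j\subset\Int P_a^{j+1},\qquad\bigcup_jP^j_a=P_a,\qquad B_j\subset\Int P^j_{b(j)} .
\]
Put $P_a^j=\emptyset$ for $a\notin\cA_j$. The boxes indexed by $\cA_j$ form a locally finite family in $\A^4_*$, so the set
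\[
U_j=\A^4_*\setminus\bigcup_a\overline W_a\times P_a^j
\]
is open. The \emph{tubes} are the sets $T_j=U_j\times(W_{b(j)}\times\Int\sC_j)\subset\cR$ and their images $T_j'$ under the exchange of the two factors. They are pairwise disjoint, because $W_{b(i)}\times\sC_i$ misses $U_j$ for $i\le j$. The base of $T_j$ is $U_j\times W_{b(j)}\times\{|z_0|<\rho_j\}$.

The tubes cover almost all points of $\cR$ outside the products $\cB_a\times\cB_b$. It remains to fill these products and to join the tubes.

\subsection{Blocks, gates and bridges}

Fix $a$ and $b$. Every set that we place in $\cB_a\times\cB_b$ is the product of $W_a\times W_b$ with a subset of $P=P_a\times P_b\subset\C^6$, so we work in $P$. The closed traces of the tubes are
\[
(P_a\setminus\Int P_a^j)\times\sC_j\quad(b(j)=b),\qquad\quad\sC_i\times(P_b\setminus\Int P_b^i)\quad(b(i)=a).
\]
They form a locally finite family of disjoint closed subsets of $P$.

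A closed \emph{block} is a translate of $\sC(\rho)\times\{|z_1|,|z_2|,|z_3|\le\rho\}$. Its ball is the concentric closed ball of radius $2D\rho$.

A \emph{gate} of a tube or block of scale $\rho$ is a system of symplectic coordinates $(\zeta,z_1,z_2,u,v)\in\C^3\times\C^2\times\R^2$ near the \emph{disc} $\Delta(\rho)\times\{0\}$, in which the closed piece is $\{\zeta\in\sC(\rho),\ u\le0\}$. We use only the following gates, in which $\zeta$ is the coordinate centred at the cell and $v\in\T$ is the angle conjugate to $u$.
\begin{enumerate}[--]
\item A block has three gates. One has $u=\pi(|z_3|^2-\rho^2)$, and the other two are obtained by permuting $z_1,z_2,z_3$ cyclically.
\item A tube $T_j$ with $b(j)=b$ and $a\in\cA_j$ has one gate in $P$. Here $(z_1,z_2,z_3)$ are the coordinates of $P_a$ and $u=\pi(s^2-|z_3|^2)$, where $s$ is the third radius of $P_a^j$. The gates of the tubes $T_i'$ are defined symmetrically.
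\end{enumerate}
At any stage, let $O$ be the complement in $P$ of the closed pieces built so far and of the discs of their gates. A gate is \emph{free} if $O$ contains the part $\{u>0\}$ of a neighbourhood of its disc.

\begin{lemma}\label{start}
When only the tubes are present, $O$ is open and connected, the discs are pairwise disjoint, and all gates are free.
\end{lemma}

\begin{proof}
The disc of $T_j$ lies in $\pa P_a^j\times B_j$, so the discs form a locally finite family. For $i<j$, this disc misses the trace of $T_i$ because $B_j\cap\sC_i=\emptyset$. For $i>j$, it misses the trace and the disc of $T_i$ because $P_a^j\subset\Int P_a^i$. It misses the trace and the disc of $T_i'$, because $B_i\subset\Int P_a^j$ if $i\le j$ and $B_j\subset\Int P_b^i$ if $i\ge j$. So $O$ is open and the gates are free.

Project the complement of the traces to $P_a$. The fibre over a point which is in no cell is $P_b$ minus finitely many cells. The fibre over a point of $\sC_i$ is $\Int P_b^i$ minus some cells $\sC_j$ with $j<i$, which all lie in $\Int P_b^i$; it is empty for only finitely many $i$. By $(*)$, the non-empty fibres and the image are connected. Hence the complement of the traces, being open, is connected. Removing the discs, which have codimension $9$, does not disconnect it.
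\end{proof}

\begin{lemma}\label{bridge}
Suppose that $O$ is open and connected. Take two free gates with disjoint discs, of scales $\rho_0$ and $\rho_1$, and replace $(u,v)$ by $(1-u,-v)$ in the second. For all small $\delta$, a neighbourhood of
\[
\{\,|p|\le\delta,\quad|z_0|,|z_1|,|z_2|\le\delta,\quad-\delta\le u\le1+\delta,\quad|v|\le\delta\,\}\subset T^*S\times\C^3\times\R^2
\]
has a smooth symplectic embedding in $P$ which sends the part $0<u<1$ into $O$, which reads $\iota_{\rho_0}\times\mathrm{id}$ in the first gate for $u\le0$, and which reads $\iota_{\rho_1}\times\mathrm{id}$ in the second gate for $u\ge1$.
\end{lemma}

The image of this set is called a closed \emph{bridge}.

\begin{proof}
Join the centres of the two discs by an embedded arc, parametrized by $u\in[0,1]$, which follows the $u$-axes near its ends and has its interior in $O$. The stabilizer of a non-zero vector in the linear symplectic group is connected. So there is a symplectic frame along the arc which contains the tangent vector and agrees with the frames of the gates near the ends. By Moser's argument, the two gates extend to a symplectic embedding of a neighbourhood of the compact set
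\[
\big(\Delta(\rho_0)\times\{u=0\}\big)\ \cup\ \big(\{0\}\times\{0\le u\le1\}\big)\ \cup\ \big(\Delta(\rho_1)\times\{u=1\}\big),
\]
where $z_1=z_2=v=0$. Since the gates are free, we may shrink this neighbourhood so that its part $0<u<1$ is sent into $O$.

For small $\tau>0$ let $\rho(u)$ be equal to $\rho_0$ for $u\le\tau$, to $\tau$ on $[2\tau,1-2\tau]$ and to $\rho_1$ for $u\ge1-\tau$, and let it be monotone in between. The points $\zeta=\rho(u)s$, with $s\in S$ and $0\le u\le1$, lie in the above neighbourhood. It suffices to compose the embedding with the cotangent lift of
\[
(s,t,u)\longmapsto\big(\rho(u)s+t\,\mathsf n(s),\,u\big),
\]
extended by the identity in $(z_1,z_2)$. This lift preserves $u$ and is an embedding for small $|t|$.
\end{proof}

By $(*)$, adding a bridge, or a block whose ball lies in $O$, leaves $O$ open and connected. The unused gates remain free, and the gates of a new block are free.

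We now repeat the following operation. Choose finitely many disjoint closed balls in $O$, filling at least half of its volume, and put a block in each. Join by bridges the first gate of each new block to the second gate of the preceding block, so that all blocks of $P$ form one chain. Then join the third gate of one new block to the first unused tube gate, in a fixed enumeration.

The volume of $O$ tends to $0$, and the discs and the boundaries of the pieces are null. So the open pieces fill $P$ up to a null set, and every tube gate is joined to the chain. We do this for all $(a,b)$, and let $\cU'$ be the union of all open tubes, blocks and bridges. It has full measure in $\cR$.

\subsection{The manifold $X$}

From now on each piece and each base includes the factor $\A^{N-8}$, and blocks and bridges include their factor $W_a\times W_b$. Two pieces overlap only at an end of a bridge. There the change of coordinates is the identity of $T^*S$ times a symplectic map between the bases. Gluing the bases by these maps gives a symplectic manifold $X$ and the identification $\cU=\{|p|<\delta(x)\}$. The manifold $X$ is Hausdorff because $S\times X$ injects continuously in $\A^N$. On $\cU$ the Hamiltonian $H_0$ is a function $H_X(x)$ without critical points.

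\begin{lemma}\label{conn}
The levels of $H_X$ are connected.
\end{lemma}

\begin{proof}
By Theorem~\ref{C}(i), each positive level of $G$ is diffeomorphic to $\T^4\times S^3$. By $(*)$, its intersection with $U_j$ is non-empty and connected.

Write $G=g_b(J)$ on $\cB_b$, where $b=b(j)$. Let $\Sigma_j$ be the level $H_X=e$ in the base of $T_j$, and define $\Sigma_j'$ likewise for $T'_j$. The projection of $\Sigma_j$ onto
\[
\{(J,r')\mid g_b(J)+h'(r')<e\}
\]
is a submersion with connected fibres. This set is convex in the coordinates $(g_b,r')$. So $\Sigma_j$ is connected.

Suppose that $\Sigma_j$ is non-empty. If $a\in\cA_0$ and $G$ is small enough on $\cB_a$, then $g_a+g_b+h'$ takes the value $e$ at some point of $W_a\times W_b\times\A^{N-8}$. Keeping this point fixed and following the chain of $\cB_a\times\cB_b$, we pass within the level from $\Sigma_j$ to $\Sigma_i'$, for any large $i$ with $b(i)=a$. The same $a$ and $i$ can be used for two values of $j$. Thus all the $\Sigma_j$ lie in one component, which contains some $\Sigma_i'$. By symmetry it contains all the $\Sigma_i'$. Finally, any point of the level in the base of a block or bridge is joined to a tube along its chain.
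\end{proof}

\subsection{The Hamiltonian $H_*$}

For each $j$, choose a smooth function $d_j\ge0$ on $\A^4_*$ with $\{d_j>0\}=U_j$, as follows. In small disjoint neighbourhoods of the closed boxes indexed by $\cA_j$, it is a function of $J,|z_1|^2,|z_2|^2,|z_3|^2$. Elsewhere it equals $1$. It is tame and commutes with $G$. We call \emph{integrals} of a base the following commuting functions:
\begin{center}
\begin{tabular}{ll}
for $T_j$ (and symmetrically $T_j'$): & $G(x_1),\ d_j(x_1),\ J(x_2),\ r',\ |z_0|^2$;\\[2pt]
for a block: & $J(x_1),\ J(x_2),\ r',\ |z_0|^2,\dots,|z_3|^2$;\\[2pt]
for a bridge: & $J(x_1),\ J(x_2),\ r',\ |z_0|^2,|z_1|^2,|z_2|^2$.
\end{tabular}
\end{center}
They are tame, and $H_X$ is a function of them. For tubes and blocks their common level sets are compact.

Let $\chi$ be smooth, with $\chi=0$ on $[1,\infty)$ and $\chi'<0$ on $(-\infty,1)$. Choose a sequence of functions $K_k\ge0$, each compactly supported in one open piece, such that the sets $\{K_k>0\}$ cover every piece. We take them of the form
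\[
\chi(E^2/\delta_k^2)\,\zeta_k(\text{integrals})\qquad\text{or}\qquad\chi(E^2/\delta_k^2)\,\zeta_k(\text{integrals},u)\,\chi(v^4/\delta_k^4),
\]
with $\zeta_k\ge0$, the second form being used for bridges. Set
\[
K=\sum_kc_kK_k,\qquad H_*=H_0+K,
\]
with $c_k>0$ decreasing very fast. This is a limit of moves. We have $K>0$ on $\cU$, $\pa_EK<0$ for $0<E<\delta(x)$, and $\{K,H_X\}=0$. For $c>0$ the set $\{K\ge c\}$ is compact in $\cU$ and invariant, so $\cU$ is invariant. The function $\sigma=1/E+1/K$ is a proper first integral on $\cC$. Two properties remain to be checked.

\medskip\noindent\emph{The slices are connected.}
With $K^0=K|_{E=0}$ we have $C_e=\{H_X<e<H_X+K^0\}$. Fix a vector field $w$ on $X$ with $dH_X(w)=1$. If the $c_k$ are small, then $|dK^0(w)|<1$ and the orbit of $w$ through $x$ exists up to time $K^0(x)$. The orbit of a point of $C_e$ then stays in $C_e$ until it reaches $H_X^{-1}(e)$. By Lemma~\ref{conn}, $C_e\cup H_X^{-1}(e)$ is a connected manifold with boundary. Its interior $C_e$ is therefore connected.

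\medskip\noindent\emph{The flow $\psi^t$ is tame.}
In the coordinates $(E,x)$ its generator is $X_{H_*(E,\cdot)}/\pa_EH_*$, and $E$ is constant. By Lemma~\ref{tame1}, it suffices to show that, for fixed $E$, the compactly supported ergodic measures of $H_*(E,\cdot)$ on $X$ have zero exponents.

Enlarge the base of each bridge by letting $v$ run over all of $\T$ where $u<0$ or $u>1$. Then $(u,v)$ ranges over a surface made of two annuli joined by a strip. If the bridges are thin, these enlarged bases are pairwise disjoint. Their complement in the base of a tube or block is invariant under the flows of the integrals. Along this complement, $H_*(E,\cdot)$ has the same infinite jet as a function of the integrals. So the complement is invariant, and Lemma~\ref{tame2} applies to the measures it carries.

Any other ergodic measure is carried by one enlarged base. There, for fixed values of the integrals of the bridge, the Hamiltonian has the form
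\[
a_0(u)+\sum_ka_k(u)\,\chi(v^4/\delta_k^4),\qquad a_k\ge0 .
\]
The $v$-derivatives of all terms have the same sign. At a critical point, each term must therefore satisfy $v=0$, or $|v|\ge\delta_k$, or $a_k=a_k'=0$. In all cases its derivatives $\pa_v^2$ and $\pa_u\pa_v$ vanish. So every critical point is degenerate, and Lemma~\ref{tame2} applies again. Theorem~\ref{D} is proved.\qed

\section{Coupling and accessibility---proof of Theorem~\ref{E}}\label{s4}

\subsection{Admissible couplings}

The reflection of the double $S$ induces an involution $\kappa$ of $Y$. It commutes with $g^t$ and preserves the strong stable and unstable foliations $W^s$ and $W^u$. Its fixed points lie on closed orbits. Let $\gamma$ be a closed orbit fixed pointwise by $\kappa$, let $y_0\in\gamma$, and let $o$ be an orbit homoclinic to $\gamma$. The set $\Lambda=\gamma\cup o\cup\kappa o$ is compact.

Let $(\lambda,\beta^s,\beta^u)$ be the coframe dual to $R$ and to the stable and unstable horocycle fields, so that $\mathcal L_R\beta^u=\beta^u$. Put $\cC^A=\{\sigma\le A\}$. If $f$ has compact support, then $Y\times\cC^A$ is compact and invariant under the flow $\phi^t$ of $V_f$ for all large $A$.

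\begin{Def}
A smooth function $f$ with compact support in $(Y\setminus\Lambda)\times\cC$ is \emph{admissible} if $|f|<E_0/2$ and there is a continuous invariant splitting $T(Y\times\cC)=\R\xi^s\oplus E^c\oplus\R\xi^u$, with $\beta^s(\xi^s)=\beta^u(\xi^u)=1$, such that:
\begin{enumerate}[(a)]
\item for each large $A$ there is $T>0$ such that, on $Y\times\cC^A$,
\[
\|D\phi^T|_{\R\xi^s}\|,\ \|D\phi^{-T}|_{\R\xi^u}\|<\exp(-3T/4),\qquad\|D\phi^{\pm T}|_{E^c}\|<\exp(T/4);
\]
\item the projections of $\xi^s,V_f,\xi^u$ to $TY$ are everywhere independent;
\item $a_f:=(\mathcal L_{V_f}\beta^u)(\xi^u)>\frac12$.
\end{enumerate}
\end{Def}

The function $0$ is admissible, since $\psi^t$ is tame. Suppose that $f$ is admissible and that $f'$ has compact support in $(Y\setminus\Lambda)\times\cC$. By the persistence of partial hyperbolicity \cite{HPS}, $f+\eta f'$ is admissible for small $\eta$. Its splitting differs from that of $f$ only on a compact set, and depends continuously on $\eta$.

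The fields $\xi^s,\xi^u$ are tangent to the levels of $e$, because $de$ is invariant. They are uniquely integrable, and their flows depend continuously on the point and on $\eta$. The \emph{class} of a point is its orbit under the group generated by the flows of $\xi^s$, $\xi^u$ and $V_f$.

\begin{prop}\label{access}
Let $f$ be admissible and let $A$ be large. There is a smooth compactly supported $f'$ such that, for all small $\eta>0$, the function $f+\eta f'$ is admissible and any two points of $Y\times\cC^A$ with the same $e$ are in the same class.
\end{prop}

The idea is to create very short loops whose holonomy is exactly a small translation. Repeating such a loop many times gives a path in one class which follows the translation flow over a definite distance. A degree argument then applies at a scale independent of $\eta$.

\subsection{Proof of Proposition~\ref{access}}

\noindent\textbf{Step 1. A local projection.}
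Let $W^{cs}_{\rm loc}$ and $W^{cu}_{\rm loc}$ be compact local weak stable and unstable manifolds of $\gamma$, respectively forward and backward invariant. We take them so small that $f$ vanishes near their products with $\cC$.

Take a point close to $\{y_0\}\times\cC$. Follow $\xi^u$ to the transverse hypersurface $W^{cs}_{\rm loc}\times\cC$, where the dynamics is unperturbed. Then follow the stable leaf to $\gamma\times\cC$, and the flow to $\{y_0\}\times\cC$. This defines a continuous map $\Pi$ from a neighbourhood of $\{y_0\}\times\cC$ to $\cC$ such that $\Pi(y_0,c)=c$ and $(y_0,\Pi z)$ is in the class of $z$. Our function $f'$ will also vanish near $W^{cs}_{\rm loc}\times\cC$. So the same construction for $f+\eta f'$ gives maps $\Pi_\eta$, which converge to $\Pi$ locally uniformly.

\medskip\noindent\textbf{Step 2. Reaching $\{y_0\}\times\cC$.}
For the coupling $f$, the set $Y\times\cC^A$ is a union of classes, since the dynamics is unperturbed on its invariant complement. The closure of one of these classes is compact and invariant under the three flows. Take a point of this closure whose projection to $Y$ is nearest to $y_0$. If this projection were not $y_0$, then by (b) one of the three flows, run forwards or backwards, would decrease the distance. So the class accumulates on $\{y_0\}\times\cC^A$.

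By compactness, there are finitely many compositions of the three flows such that each point of $Y\times\cC^A$ is sent by one of them into a given small open neighbourhood of $\{y_0\}\times\cC^A$. This property persists for small $\eta$. Applying $\Pi_\eta$, we conclude that for $f+\eta f'$ the class of every point of $Y\times\cC^A$ meets $\{y_0\}\times\cC^{A+1}$.

\medskip\noindent\textbf{Step 3. The translations.}
Call \emph{cube} a set $\{|x-x^0|_\infty<\rho,\ |e-e^0|<\rho\}$, in a Darboux chart of $X$, such that the closed set obtained by replacing $\rho$ with $6\rho$ lies in $\cC$ and in the chart. Two points of $\cC^{A+1}$ with the same $e$ are joined in their level by a finite chain of overlapping cubes, because $C_e$ is connected. The same chain works for nearby pairs. By compactness, finitely many cubes suffice for all pairs.

Choose compactly supported smooth functions $F_1,\dots,F_l$ on $\cC$ whose Hamiltonian flows in $x$ include the $2d$ coordinate translations on each of the enlarged cubes.

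\medskip\noindent\textbf{Step 4. The loops.}
The orbit $o$ contains points $y_1\in W^u_{\rm loc}(y_0)$ and $y_2\in W^s_{\rm loc}(y_0)$ arbitrarily close to $y_0$. By the local product structure, there are $m\in W^s_{\rm loc}(y_1)$ and a small $t_0$ with $g^{t_0}m\in W^u_{\rm loc}(y_2)$. For small $\tau>0$ consider the loop
\begin{equation}\label{loop}
y_0\to g^{-\tau-t_0}y_0\xrightarrow{\,s\,}g^{-\tau-t_0}y_2\xrightarrow{\,u\,}g^{-\tau}m\to g^{\tau}m\xrightarrow{\,s\,}g^\tau y_1\xrightarrow{\,u\,}g^\tau y_0\to y_0 .
\end{equation}
Its legs follow the stable leaves, the unstable leaves, or the flow (unmarked arrows). The total flow time is $-t_0$. The loop is as short as we wish. The forward orbits of its stable legs and the backward orbits of its unstable legs stay close to $\Lambda$, hence away from the projection of the support of $f$. The same holds for its image under $\kappa$.

The point $m$ is homoclinic to $\gamma$ and does not belong to $W^{cs}_{\rm loc}\cup W^{cu}_{\rm loc}$. On the other hand, near $\gamma$, any finite union of homoclinic orbits is contained in $W^{cs}_{\rm loc}\cup W^{cu}_{\rm loc}$. So the orbit of $m$ differs from finitely many given homocl inic orbits as soon as the loop is short enough. It also differs from its own image under $\kappa$: if $\kappa m=g^tm$, then $m=g^{2t}m$, so $t=0$ and $m$ would be a fixed point of $\kappa$, hence periodic.

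We can therefore choose successively $l$ short loops, with data $m_i,t_i,\tau_i$, such that the orbits of the points $m_i$ and $\kappa m_i$ are all distinct and disjoint from $\Lambda$. Their union with $\Lambda$ is a compact set $\Lambda'$, which near $m_i$ is a single arc of orbit.

Near $m_i$ take flow box coordinates $(t,\upsilon)\in\R\times\R^2$ in which $g^tm_i=(t,0)$ and $\lambda=dt$ at the points where $\upsilon=0$. Put
\[
f'=\sum_{i=1}^l b_i(t)\,\chi_i(\upsilon)\,F_i\circ\psi^{t_i-t}.
\]
Here $b_i$ is supported in $(-\tau_i,\tau_i)$ and has integral $-1$, and $\chi_i=1$ near $0$. We take the supports so small that the $i$th term vanishes near $W^{cs}_{\rm loc}$ and near all of $\Lambda'$ except the arc $\{g^tm_i\mid|t|<\tau_i\}$.

\medskip\noindent\textbf{Step 5. Their holonomy.}
We lift the loops to paths inside a class of $f+\eta f'$. Let $\ell$ be a stable leg, with endpoints $y$ and $y'$. For large $T$ the arc $g^T\ell$ lies in $W^{cs}_{\rm loc}$. The tangent vectors of $g^T\ell\times\{\psi^Tc\}$ then contract at rate $1$, so this arc is tangent to $\xi^s$. Its image under $\phi^{-T}$ is also tangent to $\xi^s$. This image joins $(y,c)$ to $(y',c)$, because the forward orbits of $y$ and $y'$ avoid the perturbation. It depends continuously on $c$, and tends to $\ell\times\{c\}$ as $\eta\to0$, because the forward orbit of $\ell$ avoids the support of $f$. Unstable legs are treated in the same way.

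The flow legs are unperturbed, except the one through $m_i$. Over this leg the term $\xi$ in \eqref{Vf} vanishes. So the leg lifts to an orbit, along which
\[
\dot x=-X_{E_0}-\eta\,b_i(t)\,X_{F_i\circ\psi^{t_i-t}} .
\]
Writing the point of $\cC$ as $\psi^{t-t_i}\tilde c(t)$, we get $\dot{\tilde c}=-\eta\,b_i(t)X_{F_i}(\tilde c)$. Hence the lift of the $i$th loop takes $(y_0,c)$ to $(y_0,\psi^{-t_i}\Phi^{\eta F_i}c)$. The lift of its image under $\kappa$, run backwards, has holonomy $\psi^{t_i}$.

Concatenating the two lifts and applying $\Pi_\eta$, we obtain a continuous map $\Gamma_i(t,c)\in\cC$, for $t\in[0,1]$ and $c$ in the enlarged cubes. The point $(y_0,\Gamma_i(t,c))$ is in the class of $(y_0,c)$, and
\[
\Gamma_i(0,c)=c,\qquad\Gamma_i(1,c)=\Phi^{\eta F_i}c .
\]
By taking first the loops short and then $\eta$ small, we make $\Gamma_i(t,c)$ uniformly as close to $c$ as we wish.

\medskip\noindent\textbf{Step 6. The degree argument.}
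For $s=\eta(k+t)$, with $k\in\Z$ and $t\in[0,1]$, put
\[
\Upsilon_i^s(c)=\Gamma_i\big(t,\Phi^{k\eta F_i}c\big).
\]
This is continuous in $(s,c)$, stays in the same class, and is uniformly close to $\Phi^{sF_i}c$. No error accumulates with $k$.

Let $c=(x,e)$ lie in one of our cubes, with translations generated by $F_1,\dots,F_{2d}$, say. The $x$-component of
\[
s\in[-3\rho,3\rho]^{2d}\longmapsto\Upsilon_1^{s_1}\circ\dots\circ\Upsilon_{2d}^{s_{2d}}(c)
\]
is within $\rho$ of $x+s$. By Brouwer's theorem its image contains $x+[-2\rho,2\rho]^{2d}$. So, above $y_0$, each level of the cube lies in one class. By Step 3 the same holds for each level of $\cC^{A+1}$, and Step 2 completes the proof.\qed

\subsection{From accessibility to ergodicity}

We use the following result. It is Theorem~2.1 in the arXiv version of \cite{BW}, combined with Hopf's argument, by which invariant sets are essentially saturated by both strong foliations.

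\begin{thmnonb}[Burns--Wilkinson]
Consider a $C^2$ volume preserving diffeomorphism of a closed manifold which is partially hyperbolic and centre bunched. Then the set of Lebesgue density points of any measurable invariant set is a union of strong stable leaves and a union of strong unstable leaves.
\end{thmnonb}

The rates in (a) imply centre bunching, since $\frac34>\frac14+\frac14$.

\begin{lemma}\label{erg}
Let $f$ be admissible. A measurable $V_f$-invariant function on $Y\times C_e$ is almost everywhere constant on any open set contained in one class.
\end{lemma}

\begin{proof}
Take an arbitrarily large regular value $A$ of $\sigma|_{C_e}$, and form the closed manifold
\[
\widehat C=\{(c,t)\in C_e\times\R\mid\sigma(c)+t^2=A\}.
\]
Since $V_f\,\sigma=0$ near $\sigma=A$, the field $V_f$ lifts to a smooth field on $Y\times\widehat C$. Multiply $E\nu$ by a positive function of $\sigma$ which equals $1$ on the support of $f$ and $(A-\sigma)^{-1/2}$ near $\sigma=A$. The result lifts to a smooth positive invariant density.

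Near $t=0$ the lifted flow is the product of $g^t$ and a tame flow. Elsewhere it is a copy of $\phi^t$. So a large time map satisfies (a), and the theorem applies. The set of density points of a flow-invariant set is thus a union of classes. Applying this to the sublevel sets of the function gives the lemma.
\end{proof}

We can now pass to the limit. Put $L_fu=(E_0+f)\,V_fu$, and let $\|\cdot\|_e$ be the norm of $L^1(Y\times C_e,\nu)$. Let $\mathcal F$ be the space of continuous compactly supported functions on $Y\times\cC$ whose integral on every level $Y\times C_e$ is zero. Any continuous compactly supported function of zero integral on one level extends to an element of $\mathcal F$. Choose a sequence $(w_k)$ in $\mathcal F$ such that each element of $\mathcal F$ is the uniform limit of a subsequence with supports in a fixed compact set.

Start from $f_0=0$. Given $f_{k-1}$, let $f_k$ be given by Proposition~\ref{access}, with $A$ so large that the interior of $Y\times\cC^A$ contains the support of $w_k$. Fix $e$. A bounded function on $Y\times C_e$ which annihilates $L_{f_k}u$ for all $u\in C_c^\infty$ is invariant. By Lemma~\ref{erg} it annihilates $w_k$. The Hahn--Banach theorem therefore gives $u\in C_c^\infty(Y\times\cC)$ with $\|w_k-L_{f_k}u\|_e<1/k$. The same $u$ works on nearby levels, and $L_{f_k}$ commutes with multiplication by functions of $e$. A partition of unity in $e$ gives $u_k\in C_c^\infty(Y\times\cC)$ with
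\[
\sup_e\|w_k-L_{f_k}u_k\|_e<1/k .
\]
We take the later moves so small that $f=\lim f_k$ satisfies $\sup_e\|w_k-L_fu_k\|_e\le1/k$ for all $k$.

Let $B\subset Y\times C_e$ be a measurable union of orbits of $V_f$. Then $\int_BL_fu_k\,\nu=0$ for all $k$. Hence $\int_Bw\,\nu=0$ for all $w\in\mathcal F$, and the indicator function of $B$ is constant almost everywhere. This proves (i).

Each $f_k$ satisfies \eqref{expand} with $a=a_{f_k}$, as one sees by differentiating $\beta^u(D\phi^t\xi^u)$ in $t$. If the moves are small, the fields $\xi^u$ and the functions $a_{f_k}$ converge locally uniformly, and (ii) follows.\qed

\section{Proof of Theorems~\ref{A} and~\ref{B}}\label{s5}

\subsection{The Hamiltonian $H$}

Take $G$ from Theorem~\ref{C} with $\eps/4$ in place of $\eps$. Define $H_0$ by \eqref{H0}, using the first choice of $h'$ for Theorem~\ref{A}, and the second choice with $N=n+1$ for Theorem~\ref{B}. Apply Theorems~\ref{D} and~\ref{E}, taking the moves $f_k$ so small that $|\pa_ef_k|<\frac12|\pa_eE_0|$.

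Integrating this inequality from the ends of each interval of values of $e$, we get $|f|\le\frac12\min(E_0,\delta(x)-E_0)$. So $e\mapsto(E_0+f)(y,x,e)$ is still a diffeomorphism onto $(0,\delta(x))$. Let $\cU^*=\cU\setminus\{p=0\}$. Define $H$ on $\cU^*$ by
\[
E=(E_0+f)(y,x,H),
\]
and put $H=H_*$ elsewhere. By the implicit function theorem, each move of $f$ induces a move of $H$ supported in $\cU^*$. So $H$ is smooth, $H-H_0$ is as small as we wish, and $H-H_0$ vanishes to infinite order outside $\cU$. The sets $\cU$ and $\cU^*$ are invariant.

In the first case we can keep $r\cdot\pa_rH\ge\frac14|r|^2$, with $H=0$ on $\{r=0\}$. The positive levels are then compact and regular. In the second case we keep $\pa_{r_N}H\ge\frac12$. Below, $e>0$ in the first case and $e=0$ in the second.

\medskip\noindent\emph{Ergodicity.}
The set $\cU^*\cap H^{-1}(e)$ is identified with $Y\times C_e$, the induced two-form is $\Omega_f$, and $X_H=(\pa_EH)\,V_f$. The set $\{p=0\}$ has codimension two in $\A^N$, so it is null in the level. By Theorem~\ref{E}(i), the flow is ergodic on $\cU\cap H^{-1}(e)$.

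\medskip\noindent\emph{Density.}
The projection $H_0^{-1}(e)\to\A^8$ is a submersion on the dense subset where $dh'\ne0$. Since $\cU'$ is dense in $\A^8$, the set $\cU$ meets every non-empty open subset of $H_0^{-1}(e)$. An open subset of $H^{-1}(e)$ which misses $\cU$ is contained in the hypersurface $H_0^{-1}(e)$, and hence is open in it. It is therefore empty.

\medskip\noindent\emph{The tori.}
For almost every point outside $\cU$, both $x_1$ and $x_2$ belong to KAM families. Such a point lies on a product Lagrangian torus disjoint from $\cU$. On this torus the flows of $H$ and $H_0$ agree, and are linear with frequency $(\omega_1,\omega_2,\nabla h')$. The frequency maps of the families are local diffeomorphisms, so this vector is Diophantine for almost every point.

\medskip\noindent\emph{The measure.}
The set $\cU$ contains almost every point for which $x_1$ is in a box. Theorem~\ref{C}(ii) gives the lower bound $c\,\eps^{3/2}$.

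\subsection{End of the proof of Theorem~\ref{A}}

Only the entropy remains. Since $\pa_EH<0$ on $\cU^*$, the backward flow of $H$ multiplies $\xi^u$ in time $t$ by at least
\[
\exp\Big(\tfrac12\int_0^t|\pa_EH|\circ\Phi^{-sH}\,ds\Big).
\]
By Birkhoff's theorem this grows exponentially for almost every point of $\cU\cap H^{-1}(e)$. Almost every orbit returns infinitely often to a compact subset of $\cU^*$, on which $|\xi^u|$ is bounded below. So there is a non-zero Lyapunov exponent, and by symplecticity a positive one. Pesin's formula \cite{Pe} gives positive entropy.\qed

\subsection{End of the proof of Theorem~\ref{B}}

The level $H^{-1}(0)$ is a graph $r_N=-\widetilde H(\theta,r,t)$, where $(\theta,r)\in\A^n$ and $t=\theta_N$. Up to parametrization, its orbits are those of the time-periodic Hamiltonian $\widetilde H$. Let $\Psi$ be the time-one map, which is exact symplectic.

For $H_0$ this map is $\Phi^G\times\Phi^G\times\Phi^h$, which is within $\eps/2$ of $\Phi^h$. Each later move changes it by a smooth family with compact support. Taking the moves small, we get $\|\Psi-\Phi^h\|_{\alpha,L}\le\eps$.

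The trace of $\cU$ on the section $t=0$ is the open dense set $\cU'\times\A^{n-8}$. The map $\Psi$ is ergodic on it because the flow is ergodic. Outside it, $\Psi$ coincides with the product map. The arguments above then give (i) and (iii).\qed

\appendix

\section{Gevrey functions and moves}\label{appA}

Each Gevrey class is stable under products, differentiation, integration, composition, the implicit function theorem and the solution of differential equations with parameters \cite{Ko}. The same therefore holds for our smooth functions. These are the only operations needed to construct action-angle coordinates and to carry out Moser's argument.

By the Denjoy--Carleman theorem for the sequence $k!\,(\log(k+2))^{2k}$, there exist smooth bump functions. Rapidly convergent sums of them, and primitives of such sums, give the cut-off functions used above.

A smooth function with compact support belongs to a Gevrey class of exponent less than $\alpha$, so all its norms $\|\cdot\|_{\alpha,L}$ are finite. Applying this to $\pa_\eta F_\eta$ shows that a move satisfies $\|F_\eta-F\|_{\alpha,L}=O(\eta)$ for every $(\alpha,L)$. Enumerate the pairs of rationals $\alpha>1$, $L>0$. If the $k$th move has size at most $2^{-k}$ in the first $k$ of these norms, the limit is smooth. On a manifold one does the same in a countable atlas.

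\section{Tame flows}\label{appB}

\begin{lemma}\label{tame1}
A flow is tame if and only if all Lyapunov exponents of all its compactly supported ergodic measures vanish. Tameness is preserved when the vector field is multiplied by a smooth function without zeros.
\end{lemma}

\begin{proof}
The first statement is the semi-uniform subadditive ergodic theorem \cite{Sc}. For the second, write the new flow as $\phi^{\tau(t,z)}(z)$. On a compact invariant set, $|\tau|$ is comparable to $|t|$, and $\|d_z\tau\|$ is at most a constant times $|\int_0^\tau\|D\phi^s\|\,ds|$. The new derivative therefore grows subexponentially.
\end{proof}

\begin{lemma}\label{tame2}
Let $F=(F_1,\dots,F_k)$ be commuting tame Hamiltonians with compact common level sets on a symplectic manifold $Z$. Let $\Sigma$ be a symplectic surface or a point. On $Z\times\Sigma$ consider a Hamiltonian $\mathsf h(F(z),w)$ such that no function $\mathsf h(c,\cdot)$ has a hyperbolic critical point. Then all its ergodic probability measures have compact support and zero Lyapunov exponents.
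\end{lemma}

\begin{proof}
By ergodicity $F$ is constant almost everywhere. A recurrent orbit of a Hamiltonian flow on a surface is periodic or stationary. So $w$ stays on a periodic orbit or at a non-hyperbolic equilibrium, and the support is compact. In both cases the derivatives of $w(t)$ with respect to $w(0)$ and $F$ grow at most polynomially.

The point $z(t)$ is obtained by applying the commuting flows of the $F_i$ for the times $\tau_i=\int_0^t\pa_{F_i}\mathsf h\,ds$. These times are $O(|t|)$, and their derivatives grow at most polynomially. As the $F_i$ are tame, the derivative of the flow grows subexponentially.
\end{proof}

\end{document}
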